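# Quasi-isometric bounded generation by root elements and a single SL₂

Claude

*Autonomous unpublished manuscript*

**Abstract.** Morris proved that isotropic $S$-arithmetic groups are quasi-isometrically boundedly generated by their standard rank-one subgroups. We show that, in $K$-rank at least two, these subgroups can be replaced by one-dimensional unipotent subgroups and one factor from an arbitrarily prescribed $\mathrm{SL}_2$. As a consequence, every $S$-arithmetic subgroup of an absolutely almost simple group of $K$-rank at least two over a number field $K$ is a product of finitely many cyclic subgroups.

## 1. Results

Let $K$ be a number field, $S$ a finite set of places containing the archimedean ones, and $\mathcal O$ the ring of $S$-integers. Let $G\subset \mathrm{SL}_N$ be a connected absolutely almost simple $K$-group with Lie algebra $\mathfrak g$. Let $\Gamma\subset G(K)$ be commensurable with $G(\mathcal O)$. For a matrix or scalar $g$ over $K$, let $\|g\|$ be the maximum of $2$ and the absolute values of its entries at the places of $S$.

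A *root vector* is a nonzero $K$-rational vector $X$ in a root space $\mathfrak g_\alpha$ of some maximal $K$-split torus. By the graded Jacobson–Morozov theorem, $X$ belongs to an $\mathfrak{sl}_2$-triple $(X,H_\alpha,Y)$, where $H_\alpha$ is the coroot and $Y\in\mathfrak g_{-\alpha}$.

### Previous results

Lubotzky, Mozes and Raghunathan [LMR] showed that each $\gamma\in\mathrm{SL}_n(\mathbb Z)$ is a product of boundedly many elements of the natural copies of $\mathrm{SL}_2(\mathbb Z)$, each of norm at most $\|\gamma\|^C$. Morris [M1, Theorem 1.2 and Proposition 5.2] proved the analogue for every isotropic $G$. His factors come from a finite set and from finitely many *standard $K$-rank-one subgroups*, each generated by the full root groups of all roots proportional to a given $K$-root. These subgroups can have arbitrarily large dimension even when $\operatorname{rank}_KG=2$. In $K$-rank one his statement is tautological. To my knowledge, it is the best general result with control on the size of the factors.

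Without such control, bounded generation by cyclic subgroups is known in $K$-rank at least two for particular families, notably:

- $\mathrm{SL}_n$ (Carter–Keller [CK]);
- split and quasi-split groups (Tavgen [Ta]);
- orthogonal groups (Erovenko–Rapinchuk [ER]);
- $\mathrm{SL}_n$ over certain orders in division algebras (Avni–Meiri [AM]).

The general case was expected (see [AM]) but, to my knowledge, open.

### New results

**Theorem A.** *Assume $\operatorname{rank}_KG\ge2$, and let $\phi:\mathrm{SL}_2\to G$ be any nontrivial $K$-homomorphism. There are a finite set $\Gamma_0\subset\Gamma$, root vectors $X_1,\dots,X_r$ and a constant $C$ such that every $\gamma\in\Gamma$ can be written as*
$$\gamma=\gamma_0\,\exp(t_1X_1)\cdots\exp(t_rX_r)\,\phi(h),$$
*where every factor lies in $\Gamma$, and*
$$\gamma_0\in\Gamma_0,\qquad t_i\in\mathcal O,\qquad h\in\mathrm{SL}_2(\mathcal O),\qquad \|t_i\|,\|h\|\le\|\gamma\|^C .$$

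For example, if $\mathcal O=\mathbb Z$, then $\gamma=\gamma_0u_1^{n_1}\cdots u_r^{n_r}\phi(h)$ with fixed unipotent $u_i\in\Gamma$, polynomially bounded exponents, and a single $h\in \mathrm{SL}_2(\mathbb Z)$.

Taking $\phi$ attached to a root vector recovers Morris's theorem. Every almost $\mathbb Q$-simple group is isogenous to a Weil restriction of some $G$, so Theorem A strengthens his theorem throughout its non-tautological range.

**Corollary B.** *If $\operatorname{rank}_KG\ge2$, then $\Gamma$ is a product of finitely many cyclic subgroups.*

The proof does not give explicit values of $r$ or $C$.

### Method and credits

We work over a ring $R$ of sequences of polynomially bounded height, and study $G(R)$ modulo its elementary subgroup. Sections 3–6 express each class in this quotient through local Steinberg symbols. The $n$-th powers of these symbols come from $\phi$, for a fixed $n$. Section 7 uses global symbols to remove what remains.

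Nonstandard models were applied to bounded generation by Carter, Keller and Paige (see [M2]). The central extension with two splittings comes from the congruence subgroup problem [BMS], and is used for ultrapowers in [AM]. Sections 5 and 7 are modelled on work of Moore [Moo], Matsumoto [Ma] and Deodhar [D]. Section 3 adapts arguments of Eichler, Wang and Platonov–Yanchevskii (see [PlR, §§1.4, 7.2]). The main outside inputs are the theorems (E1)–(E3) and (W1)–(W3) stated below.

## 2. Reduction to a statement about a ring

An isogeny sends $S$-arithmetic groups to $S$-arithmetic groups and changes $\log\|\cdot\|$ by a bounded factor. Also $\phi$ lifts to the universal cover. So **we assume that $G$ is simply connected, of $K$-rank at least two.**

For a commutative $K$-algebra $A$, let $E(A)$ be the group generated by the $A$-points of the unipotent radicals of two opposite minimal parabolic $K$-subgroups. We use the following theorems.

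- **(E1)** [PS, Theorem 1] $E(A)$ is normal in $G(A)$. It is also generated by the unipotent radicals of any pair of opposite strictly proper parabolic $A$-subgroups, for instance Borel subgroups.
- **(E2)** [Sta, Theorem 1.1] If $A$ is regular, then $G(A[Z])=G(A)E(A[Z])$.
- **(E3)** [Sta, Theorem 1.2] If $A$ is a semilocal regular domain, then $G(A)\cap E(\operatorname{Frac}A)=E(A)$.

By normality, $E(A)$ contains the $A$-points of every unipotent $K$-subgroup. It is generated by the elements $\exp(tX)$, with $t\in A$ and $X$ a root vector. It is perfect, as one sees in the $\mathrm{SL}_2$ attached to $X$.

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$ and real numbers $N_j\ge2$. We identify sequences that agree for $\omega$-almost all $j$, and statements about their terms are meant for almost all $j$. A sequence of positive reals is *moderate* if it is bounded by $N_j^C$ for some $C$. A sequence of algebraic numbers is *moderate* if its degrees are bounded and its multiplicative Weil heights are moderate.

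Let $F$ be the field of moderate sequences in $K$. Let $R^\circ$ be the ring of moderate sequences in $\mathcal O$, and put
$$R=\bigcup_{m\ge1}m^{-1}R^\circ .$$
This is a $K$-algebra with fraction field $F$.

**Theorem C.** $G(R)=E(R)\,\phi(\mathrm{SL}_2(R))$.

*Proof that Theorem C implies Theorem A.* There are countably many data $(\Gamma_0;X_1,\dots,X_r;C)$ with $C\in\mathbb N$. Finitely many of them can be merged by taking unions, concatenations and maxima. So if Theorem A fails, we can choose $\gamma_j\in\Gamma$ not represented by any of the first $j$ data. Put $N_j=\|\gamma_j\|$.

The entries of $\Gamma$ have bounded denominators, so $(\gamma_j)\in G(R)$. Theorem C gives
$$\gamma_j=\exp(t_{1j}X_1)\cdots\exp(t_{rj}X_r)\phi(h_j),$$
where the $t_{ij}$ and the entries of $h_j$ are moderate and lie in $m^{-1}\mathcal O$ for a fixed $m$.

The matrices of determinant one over $m^{-1}\mathcal O$ lie in finitely many left cosets of $\{h\in \mathrm{SL}_2(\mathcal O):\phi(h)\in\Gamma\}$. Hence $\phi(h_j)=c\,\phi(h_j')$, with $h_j'$ in this subgroup and $c\in G(K)$ independent of $j$.

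Move $c$ one step to the left. This replaces $X_r$ by the root vector $X_r'=\operatorname{Ad}(c^{-1})X_r$. The group $\{t\in\mathcal O:\exp(tX'_r)\in\Gamma\}$ has finite index in $m^{-1}\mathcal O$. So we can split off another constant factor on the left and make the parameter lie in this group.

Continuing leftwards, we obtain
$$\gamma_j=\gamma_0\exp(t'_{1j}X'_1)\cdots\exp(t'_{rj}X'_r)\phi(h'_j).$$
The parameters are moderate and integral, and $\gamma_0$ is constant. All the other factors lie in $\Gamma$, so $\gamma_0$ does too. Thus one datum represents almost all $\gamma_j$, a contradiction. ∎

## 3. The Kneser–Tits property over F

**Proposition 3.1.** $G(F)=E(F)$.

Let $F_{\mathbb Q}$ be the field of moderate rational sequences. The moderate sequences of algebraic numbers form an algebraic closure of $F_{\mathbb Q}$. A finite extension $P=F_{\mathbb Q}(\theta)$ consists of all moderate sequences in the number fields $P_j=\mathbb Q(\theta_j)$, and $[P_j:\mathbb Q]=[P:F_{\mathbb Q}]$. This follows from the usual height inequalities, applied to minimal polynomials and to the trace-dual of the power basis.

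Weak approximation holds in the following form. At the places of $P_j$ above a fixed finite set of places of $\mathbb Q$, targets of moderate absolute value can be approximated by an element of $P$ to within $\varepsilon_j$, whenever $1/\varepsilon_j$ is moderate. Coordinates in the power basis reduce this to $P_j=\mathbb Q$, where it follows from the Chinese remainder theorem.

**Lemma 3.2.** *Let $P$ be a finite extension of $F_{\mathbb Q}$, and let $d\ge1$.*

*(a) Let $D$ be a central simple algebra of degree $d$ over a number field contained in $P$. If the $P_j$ split $D$, then $P$ splits $D$.*

*(b) Let $c\in P^\times$, and let $T$ be a finite nonempty set of rational primes. Then $c$ is a norm from an extension $P'/P$ of degree $d$ with the following properties. Each place of $P_j$ above $T$ has local degree $d$ in $P'_j$. If $d$ is even, each real place with $c_j>0$ has only complex extensions.*

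*Proof.* (a) We use short vectors, in the spirit of [IRS]. Choose an $F_{\mathbb Q}$-basis $b_1,\dots,b_m$ of $D\otimes P$ whose structure constants are sequences of integers. It identifies $D\otimes P_j$ with $\mathbb Q^m$, and $|b_iz|\le H_j|z|$ in the Euclidean norm, with $H_j$ moderate.

Let $I$ be a minimal left ideal of $D\otimes P_j\cong M_d(P_j)$. Let $z$ be a shortest nonzero vector of the lattice $I\cap\mathbb Z^m$. The vectors $b_iz$ span $I$, so all successive minima lie between $|z|$ and $H_j|z|$. In a Minkowski-reduced basis, the $b_i$ therefore act by integer matrices with entries $O(H_j^2)$. These matrices define a $(D\otimes P)$-module of dimension $d$ over $P$. Hence $D\otimes P$ is split.

(b) First let $k$ be a $p$-adic field and $c_0\in k^\times$. Put $f=\gcd(v(c_0),d)$. Then $c_0$ is the norm of an element $c_1$ of the unramified extension of degree $f$, and $v(c_1)$ is prime to $d/f$. Adjoining a root of $Z^{d/f}+(-1)^{d/f}c_1$ gives an extension of $k$ of degree $d$ containing an element of norm $c_0$. Multiplying by a suitable norm-one element makes it a primitive element. So there is an irreducible monic polynomial of degree $d$ over $k$ with constant term $(-1)^dc_0$.

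Only finitely many fields $k$ occur as completions of the $P_j$ above $T$, and each $k^\times/k^{\times d}$ is finite. Rescaling finitely many fixed polynomials thus gives, at each such place, an irreducible polynomial with constant term $(-1)^dc_j$ and coefficients of moderate absolute value. By Krasner's lemma it stays irreducible under perturbations of size $\varepsilon_j$, with $1/\varepsilon_j$ moderate. At the real places in question use $Z^d+c_j$, whose lack of real roots is stable in the same sense. Approximate the intermediate coefficients in $P$, and adjoin a root. ∎

Norms from splitting fields are reduced norms. Taking $T$ to contain the primes below the ramification of $D$, we obtain:

**(N)** If $c\in P^\times$ is positive at the real places where $D\otimes P_j$ ramifies, then $c$ is a reduced norm from every algebra Brauer equivalent to $D\otimes P$.

**Lemma 3.3.** *For $D$ and $P$ as above, $SK_1(D\otimes P)=1$.*

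*Proof.* We induct on the index, allowing $P$ to vary. Recall that $SK_1$ depends only on the Brauer class and is killed by the index. The kernel of restriction to a finite extension is killed by the degree.

Let $\mathcal D$ be the division algebra equivalent to $D\otimes P$. Let $z\in\mathcal D$ have reduced norm one, and let $p$ be a prime dividing the index. Choose a maximal subfield $M\ni z$. Let $P'$ be the fixed field of a Sylow $p$-subgroup in the Galois closure of $M/P$. It suffices to show that $z$ vanishes in $SK_1(\mathcal D\otimes P')$.

By induction we may assume that $\mathcal D\otimes P'$ is a division algebra. Then its index is a power of $p$, and $MP'$ contains a cyclic extension $P_1/P'$ of degree $p$. Let $\sigma$ generate its Galois group. The centralizer $\mathcal D_1$ of $P_1$ is equivalent to $D\otimes P_1$ and has smaller index. By Hilbert 90,
$$c:=\operatorname{Nrd}_{\mathcal D_1}(z)=b/\sigma(b)\qquad\text{for some } b\in P_1^\times .$$

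We can choose $b$ positive at the real places where $\mathcal D_1$ ramifies. Indeed, if such places exist, then $p=2$ and $c$ is positive at them, so $b=1+c$ works. By (N), $b=\operatorname{Nrd}_{\mathcal D_1}(w)$ for some $w$. Let $g\in(\mathcal D\otimes P')^\times$ induce $\sigma$. Then $z\,(wgw^{-1}g^{-1})^{-1}$ has reduced norm one in $\mathcal D_1$, and induction finishes the proof. ∎

*Proof of Proposition 3.1.* For a simply connected isotropic group $H$ over a field $k$ of characteristic zero, let $W(k,H)$ be the quotient of $H(k)$ by the subgroup generated by unipotent elements. We use the following facts; see [PlR, §7.2] and [G].

- **(W1)** (Prasad–Raghunathan [PrR]) In $k$-rank at least two, $W(k,H)$ is generated by the images of the groups $W(k,H_\alpha)$, where the $H_\alpha$ are the rank-one subgroups attached to the simple $k$-roots.
- **(W2)** $W$ is trivial in types $B$ and $C$. It is also trivial for spin groups of quadratic forms and of skew-hermitian forms over quaternion algebras.
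- **(W3)** For $\mathrm{SL}_m(\mathcal D)$, $W=SK_1(\mathcal D)$. For an isotropic special unitary group over a division algebra $\mathcal D$ with an involution $\tau$ of the second kind, $W=\Sigma'/\Sigma$. Here $\Sigma'=\{z:\operatorname{Nrd}z\in k^\times\}$, and $\Sigma$ is generated by the nonzero $\tau$-symmetric elements. Moreover $[\mathcal D^\times,\mathcal D^\times]\subset\Sigma$.

The field $F$ embeds in an ultrapower of $K$, so $G$ has the same Tits index over $F$ as over $K$. In the tables of [Ti], an index of relative rank at least two has a rank-one subgroup of exceptional or trialitarian type only for $E_8$ of relative rank two. Such groups do not occur over number fields. Also, division algebras with an involution of the first kind over a number field have degree at most two.

By (W1)–(W3) and Lemma 3.3, only the unitary case remains. Here $D$ is a division algebra of degree $d$ over a quadratic extension $K_2$ of a number field $K_1$, with a $K_2/K_1$-involution $\tau$. We have $P=FK_1$ and $\mathcal D=D\otimes_{K_1}P$. Let $z\in\Sigma'$.

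The algebra $D$ ramifies only at places split over $K_1$. Apply Lemma 3.2(b) to $c=\operatorname{Nrd}z$. Take $T$ to contain the primes below the ramification of $D$, and a prime below some finite place of $K_1$ split in $K_2$. We get $c=N_{P'/P}(\theta)$, where $P'\otimes_{K_1}K_2$ is a field that splits $D$ by Lemma 3.2(a). It therefore embeds in $\mathcal D$ as a maximal subfield.

By [KMRT, Theorem 4.14], $P'$ is fixed pointwise by an involution $\operatorname{Int}(s)\circ\tau$ with $\tau(s)=s$. Then $\theta s$ is $\tau$-symmetric, so $\theta\in\Sigma$. Finally $z\theta^{-1}$ has reduced norm one, so it lies in $\Sigma$ by Lemma 3.3. Hence $\Sigma'=\Sigma$. ∎

## 4. The elementary subgroup over R

If $0\ne a\in R^\circ$, the indices $[\mathcal O:a_j\mathcal O]$ are moderate, so residue classes have moderate representatives. Hence
$$R^\circ/aR^\circ=\textstyle\prod_\omega\mathcal O/a_j\mathcal O.\tag{1}$$

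**Lemma 4.1.** *The inclusion of any finitely generated $K$-subalgebra $A_0\subset R$ factors as $A_0\to A_1\to R$, with $A_1$ a smooth $K$-domain.*

*Proof.* Let $x,y\in R^\circ$ be nonzero. Since $\mathcal O$ is Dedekind, there are $t_j\in\mathcal O$ with $x_j\mid t_jy_j$ and $y_j\mid(1-t_j)x_j$. Reducing modulo $x_jy_j$ makes $t$ moderate. So the local rings of $R^\circ$ are valuation rings, and $R$ is a Prüfer domain.

By Hironaka's theorem, the blow-up $X$ of some nonzero ideal $I\subset A_0$ is smooth. The ideal $IR$ is invertible, so $\operatorname{Spec}R\to\operatorname{Spec}A_0$ lifts to $X$. By Jouanolou's lemma there is an affine torsor $\operatorname{Spec}A_1\to X$ under a vector bundle. Its pullback to the affine scheme $\operatorname{Spec}R$ has a section. ∎

Write $R_a=R[1/a]$.

**Lemma 4.2.** *For each $x\in E(R_a)$ there is $k$ such that $x^{-1}gx\in gE(R)$ for all $g\in G(R)$ with $g\equiv1\pmod{a^k}$.*

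*Proof.* Write $x=p(1)$, with $p\in G(R_a[Z])$ and $p(0)=1$. For large $k$, depending only on $p$, the matrix $q=g^{-1}p^{-1}gp$ lies in $G(R[Z])$. Also $q(0)=1$. Lemma 4.1 and (E2) give $q(1)\in E(R)$. ∎

We will need one auxiliary subgroup.

**Lemma 4.3.** *There are a finite extension $L/K$ and a $K$-homomorphism $\psi:\operatorname{Res}_{L/K}\mathrm{SL}_2\to G$ which, over $\bar K$, maps each factor isomorphically onto the $\mathrm{SL}_2$ of a long root.*

*Proof.* Let $\alpha$ be the highest $K$-root, and take a triple $(X,H_\alpha,Y)$. The eigenvalues of $\operatorname{ad}H_\alpha$ lie in $[-2,2]$, and its $\pm2$-eigenspaces are $\mathfrak g_{\pm\alpha}$. So $J=\mathfrak g_\alpha$ is a unital Jordan algebra under $x\circ y=\frac12[[x,Y],y]$. Its Tits–Kantor–Koecher algebra is the subalgebra generated by $\mathfrak g_{\pm\alpha}$. (See [J] for the Jordan theory.)

The quadratic operator $U_x$ is a nonzero multiple of $(\operatorname{ad}x)^2(\operatorname{ad}Y)^2$. It is invertible for $x\neq0$, because $x$ lies in a triple with $H_\alpha$. Thus $J$ is a division algebra, hence separable. A generic element generates a field $L$ such that $L\otimes\bar K$ is spanned by primitive orthogonal idempotents $e_i$. These satisfy $U_{e_i}J_{\bar K}=\bar Ke_i$.

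The inclusion $L\subset J$ gives $\mathfrak{sl}_2(L)\subset\mathfrak g$, which integrates to $\psi$. We have $(\operatorname{ad}e_i)^2\mathfrak g_{\bar K}=\bar Ke_i$. So $e_i$ spans the top piece of the grading defined by its own triple, and is a highest root vector. ∎

Let $G^*$ be the quasi-split inner form of $G$. Fix a finite set of places $S_0\supsetneq S$ such that, for $v\notin S_0$:

- the residue field $k_v$ has characteristic greater than $5$, and $L$ is unramified at $v$;
- the fixed models of $G$ and $G^*$ are isomorphic semisimple $\mathcal O_v$-group schemes, split by an unramified extension;
- $\phi$ is defined over $\mathcal O_v$.

Call a nonzero $a\in R^\circ$ *admissible* if the $a_j$ are units at the places of $S_0\setminus S$.

**Lemma 4.4.** *Every $g\in G(R)$ lies in $E(R_a)$ for some admissible $a$.*

*Proof.* By Proposition 3.1, $g\in G(A_0)\cap E(\operatorname{Frac}A_0)$ for some finitely generated $A_0\subset R$. Take $A_1$ as in Lemma 4.1. For $v\in S_0\setminus S$, the set
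$$\mathfrak m_v=\{x\in R:\textstyle\lim_\omega v(x_j)=+\infty\}$$
is a prime ideal. Apply (E3) to the semilocalization of $A_1$ at the preimages of these primes. This gives $g\in E(R_a)$ with $a\notin\bigcup\mathfrak m_v$. The valuations $v(a_j)$ are then independent of $j$, so a $K^\times$-multiple of $a$ is admissible. ∎

## 5. The local computation

### 5.1. Canonical lifts and symbols

Let $V$ be a uniquely divisible nilpotent group. Let $t$ be an automorphism acting diagonalizably on its Lie algebra, with eigenvalues in $\{2,4,8,\dots\}$. In positive degrees, the integral homology of $V$ is the homology of its Lie algebra, on which $t-1$ is invertible. So $V\rtimes\langle t\rangle$ has the homology of $\mathbb Z$. Consequently, in any central extension of this group, $V$ has a unique $t$-equivariant homomorphic lift $u\mapsto\tilde u$.

We apply this to the points, over a $\mathbb Q$-algebra, of a unipotent group normalized by a split torus with weights in an open half-space. Here $t=\nu(2)$ for a suitable cocharacter $\nu$. By uniqueness, these *canonical lifts* do not depend on $\nu$. They are compatible with restriction, with conjugation by the normalizer of the torus, and with any splitting over a subgroup containing $V$ and $t$.

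Now let $A$ be a commutative $\mathbb Q$-algebra. Let $E_2(A)\subset\mathrm{SL}_2(A)$ be generated by the elementary matrices $e_\pm(z)$. Given a homomorphism from $E_2(A)$ to the base of a central extension, define, for units $x,y$,
$$\tilde w(x)=\tilde e_+(x)\tilde e_-(-x^{-1})\tilde e_+(x),\qquad \tilde h(x)=\tilde w(x)\tilde w(1)^{-1},$$
$$\{x,y\}=\tilde h(x)\tilde h(y)\tilde h(xy)^{-1},\qquad b(x,y)=[\tilde h(x),\tilde h(y)].$$
The symbols $\{x,y\}$ are central and functorial. They are trivial if the extension splits over the image of $E_2(A)$. The pairing $b$ is alternating and bimultiplicative. The lifts satisfy Steinberg's rank-one relations, so the usual identities hold ([Moo], [Ma]; for rings, [Ste, §1]):
$$\{x,y\}\{xy,z\}=\{x,yz\}\{y,z\},\qquad \{x,y\}=\{y^{-1},x\}=\{x,-xy\},\tag{2}$$
$$\{x,y\}=\{x,(1-x)y\}\quad\text{if }1-x\in A^\times,\tag{3}$$
$$\{x,yz^2\}=\{x,y\}\,b(x,z),\qquad\{xz^2,y\}=\{x,y\}\,b(z,y).\tag{4}$$

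### 5.2. The local groups

Let $a$ be admissible, and let $V_j$ be the set of places outside $S$ dividing $a_j$. Put
$$\Lambda^\circ=\prod\nolimits_\omega\prod_{v\in V_j}\mathcal O_v,\qquad \Lambda=\Lambda^\circ\otimes\mathbb Q,\qquad B=\Lambda[1/a].$$
These are subrings of $\prod_\omega\prod_{v\in V_j}K_v$. *Integral* means defined over $\Lambda^\circ$. Fix a family of uniformizers $\pi\in\Lambda^\circ$; it is a unit of $B$.

A partition of the sets $V_j$ into a bounded number of pieces decomposes these rings as finite products. We call this *cutting*.

Cut according to the decomposition group of $v$ in the splitting field of $G^*$. On each piece, $G_{\Lambda^\circ}$ is a base change of one fixed quasi-split group whose relative root system $\Psi$ is that of every $G_{K_v}$. The system $\Psi$ is irreducible, of rank at least two.

We use the following notation on such a piece. The maximal split torus is $\mathsf S$, its centralizer is $\mathsf T$, and $\mathsf U,\mathsf U^-$ are opposite maximal unipotent subgroups. The root groups are $\mathsf U_\alpha$, with $\mathsf U_{2\alpha}\subset\mathsf U_\alpha$. The group $\mathsf N$ is generated by $\mathsf T(\Lambda^\circ)$ and integral representatives $n_\alpha$ of the simple reflections. *Long* means of maximal length in $\Psi$.

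The following facts are standard at each place; see [BrT, §4].

**(Q1)** For $A=\Lambda$ or $B$, the Iwasawa decomposition gives $G(A)=\mathsf U(A)\mathsf S(A)G(\Lambda^\circ)$. (If $g=usk$ at each place, then $us=gk^{-1}\in(\mathsf{UT})(A)$, so $u$ and $s$ are $A$-points.) The Gauss decomposition gives $G(\Lambda^\circ)=\mathsf U(\Lambda^\circ)\mathsf U^-(\Lambda^\circ)\mathsf T(\Lambda^\circ)\mathsf U(\Lambda^\circ)$.

**(Q2)** A long root $\beta$ gives an embedding of $\mathrm{SL}_2$ onto the subgroup of a long absolute root. We choose these embeddings to be $\mathsf N$-conjugate to one another. The coroots of a base $\Pi$ of the subsystem of long roots form a basis of $X_*(\mathsf S)$. If $\alpha$ is not long, then $\langle\alpha,\beta^\vee\rangle=1$ for some long $\beta$.

**(Q3)** The rank-one group of a simple root $\alpha$ is of one of two kinds:

- $\mathrm{SL}_2$ over an unramified extension, with $\mathsf U_{-\alpha}=\{u(y)\}$;
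- the unramified $\mathrm{SU}_3$, with $\mathsf U_{-\alpha}=\{u(x,y):y+\bar y=x\bar x\}$ and $\mathsf U_{-2\alpha}=\{u(0,y)\}$, where $2\alpha$ is long.

An element $u\in\mathsf U_{-\alpha}$ is integral at $v$ exactly when $v(y)\ge0$. If $y\neq0$, there is a unique factorization $u=u_1m(u)u_2$ with $u_i\in\mathsf U_\alpha$ and $m(u)\in\mathsf Tn_\alpha$. The $u_i$ are integral when $v(y)\le0$. Conjugation by $s\in\mathsf S$ multiplies $y$ by $\alpha(s)^{-1}$ in the first case and by $\alpha(s)^{-2}$ in the second.

**Lemma 5.1.** *$G(\Lambda)=E(\Lambda)$ and $G(B)=E(B)$. In particular, these groups are perfect.*

*Proof.* We may cut. By (E1), (Q1) and (Q2), it suffices to treat $\mathsf T(\Lambda^\circ)$. This is the product of the integral tori of the groups in (Q3), each parametrized by the units $z$ of an unramified extension. The element with parameter $z=y/y'$ has the form $m(u)m(u')^{-1}$. For $\mathrm{SU}_3$, choose the unit $y'$ so that $y'$ and $zy'$ have unit trace. These traces are norms, so the required $u,u'$ exist. ∎

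Put
$$\mathcal M_a=H_2(G(B),\mathbb Z)\,/\,\operatorname{im}H_2(G(\Lambda),\mathbb Z),$$
written multiplicatively. The universal central extension of $G(B)$ has a quotient
$$1\to\mathcal M_a\to\hat G\to G(B)\to1 .$$
The group $\hat G$ is perfect and splits uniquely over $G(\Lambda)$. We regard $G(\Lambda)$ as a subgroup of $\hat G$.

Let $\lambda(x)=\phi(\operatorname{diag}(x,x^{-1}))$. Let $\mathcal M_a^\phi\subset\mathcal M_a$ be generated by the commutators of lifts of $\lambda(x)$ and $\lambda(y)$, for $x,y\in B^\times$.

Over the maximal unramified extension $K_v^{\rm ur}$, the group $G$ is split. Matsumoto [Ma] gives a central extension of $G(K_v^{\rm ur})$ by $\bar k_v^\times$ whose symbol on every long root $\mathrm{SL}_2$ is the tame symbol
$$(x,y)_v=(-1)^{v(x)v(y)}\,\overline{x^{v(y)}y^{-v(x)}} .$$
It splits over the integral points. Indeed, over a local ring the kernel of the Steinberg group is generated by symbols of units [Ste, Theorem 2.13], whose tame symbols are trivial.

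Let $\mathcal T_a$ be $\prod_\omega\prod_{v\in V_j}k_v^\times$, modulo the families supported in a finite set of places independent of $j$. Define $\bar{\mathcal T}_a\supset\mathcal T_a$ in the same way with $\bar k_v$. Matsumoto's extensions define a homomorphism $H_2(G(B),\mathbb Z)\to\bar{\mathcal T}_a$. Since $G(\Lambda)=\bigcup_mG(\Lambda^\circ[1/m])$, it kills $H_2(G(\Lambda),\mathbb Z)$. We obtain
$$\partial:\mathcal M_a\to\bar{\mathcal T}_a .$$

**Proposition 5.2.** *The image of $\partial$ lies in $\mathcal T_a$. There is an integer $n\geq 1$, independent of $a$, such that $\partial\xi\in\mathcal T_a^{\,n}$ implies $\xi\in\mathcal M^\phi_a$.*

*Proof.* Preimages of commuting perfect subgroups commute in a central extension. Together with the Künneth formula, this shows that $\mathcal M_a$, $\mathcal M_a^\phi$, $\partial$, and all lifts and symbols decompose under cutting. So we may cut freely. Write $\mathcal M=\mathcal M_a$, and let $\{x,y\}$ and $b(x,y)$ refer to a long root. By (Q2), they do not depend on which one.

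**Step 1: the symbols $\{x,y\}$, with $x,y\in B^\times$, generate $\mathcal M$.**

Divide $\hat G$ by these symbols. We must show that now $\mathcal M=1$.

For long $\beta$, the map $\tilde h_\beta$ is now a homomorphism. For $t\in\mathsf T(B)$ we have $t\tilde w_\beta(x)t^{-1}=\tilde w_\beta(\beta(t)x)$. Hence $t$ centralizes $\tilde h_\beta(x)$, and
$$t\tilde w_\beta(1)t^{-1}=\tilde h_\beta(\beta(t))\,\tilde w_\beta(1).\tag{5}$$
Likewise $g\tilde h_\beta(x)g^{-1}=\tilde h_{g\beta}(x)$ for $g\in\mathsf N$.

By (Q2), the $\tilde h_\beta(x)$ with $\beta\in\Pi$ generate an isomorphic lift $\tilde S$ of $\mathsf S(B)$. By (5), it is normalized by $\tilde w_\beta(1)$ for $\beta\in\Pi$. So it contains $\tilde h_\beta(x)$ for every long $\beta$, and it is normalized by $\mathsf N$.

Let $\tilde U$ and $\tilde U_\alpha$ be the canonical lifts of $\mathsf U(B)$ and $\mathsf U_\alpha(B)$. On $\Lambda$-points, these lifts and $\tilde S$ agree with the splitting over $G(\Lambda)$. We claim that, for each simple root $\alpha$,
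$$\tilde U_{-\alpha}\subset\tilde U_\alpha\,\tilde S\,G(\Lambda^\circ).\tag{6}$$

Let $u\in\mathsf U_{-\alpha}(B)$. The integral case is trivial, so after cutting we may assume $v(y)<0$ at all places. For any long root, the identity
$$\tilde e_-(y)=\tilde e_+(y^{-1})\,\tilde h(-y^{-1})\,\tilde w(1)\,\tilde e_+(y^{-1})\tag{7}$$
gives the required factorization.

Suppose that $\alpha$ is not long. Put $\tilde m(u)=\tilde u_1^{-1}\tilde u\tilde u_2^{-1}$. Since $u_2$ is integral, it suffices to show that $\tilde m(u)$ lies in the group $\tilde S\mathsf N$. This assertion is unchanged when $u$ is conjugated by $\mathsf S(B)$. By (Q2), (Q3) and cutting, we may therefore assume one of the following.

- $v(y)=0$ everywhere. Then $u,u_1,u_2$ are integral, so $\tilde m(u)\in\mathsf N$.
- The group is $\mathrm{SU}_3$, and $v(y)=-1$ everywhere. Then $x$ is integral, and $u=u(0,y-x\bar x/2)\,u(x,x\bar x/2)$ with integral second factor. Applying (7) to $2\alpha$ gives $\tilde m(u)=\tilde s\tilde u_3k$, with $\tilde s\in\tilde S$, $u_3\in\mathsf U_\alpha(B)$ and $k$ integral. In $G(B)$ we have $u_3k=tn_\alpha$ for some $t\in\mathsf T(B)$. Thus $u_3^{-1}t$ is integral, and so are $u_3$ and $t$. Hence $\tilde u_3k\in\mathsf N$.

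This proves (6).

The set $\mathcal X=\tilde U\tilde SG(\Lambda)$ is stable under left multiplication by $\tilde U$, $\tilde S$ and $\mathsf T(\Lambda^\circ)$. Write $\tilde U=\tilde U'\tilde U_\alpha$, where $\tilde U'$ involves the other positive roots. Then (6) gives
$$n_\alpha\mathcal X=\tilde U'\tilde S\tilde U_{-\alpha}G(\Lambda)\subset\mathcal X .$$
So $\mathcal X$ is stable under $\langle\tilde U,\tilde S,\mathsf N\rangle$. This group surjects onto $G(B)$ by (Q1), so it equals the perfect group $\hat G$. Thus $\mathcal X=\hat G$.

If $\tilde u\tilde sk\in\mathcal M$, then $us\in G(\Lambda)$, so $u$ and $s$ are $\Lambda$-points. Hence $\tilde u\tilde sk\in G(\Lambda)\cap\mathcal M=1$. This proves Step 1, and we return to the original $\hat G$.

**Step 2: there is $\ell\geq1$, independent of $a$, with $b(x,y)^\ell\in\mathcal M^\phi_a$ for all $x,y$.**

At each place, $\lambda$ is $G(\mathcal O_v)$-conjugate to a cocharacter of $\mathsf S$. Its length for the Killing form is fixed, so there are finitely many possibilities. After cutting and conjugating, assume $\lambda\in X=X_*(\mathsf S)$.

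For fixed $x,y$, the commutator of lifts of $\mu(x)$ and $\nu(y)$ is bilinear in $\mu,\nu\in X$ and invariant under the Weyl group $W$. It therefore factors through the coinvariants $(X\otimes X)_W$. Since $\Psi$ is irreducible, this finitely generated group has rank one, and $\lambda\otimes\lambda$ has infinite order in it. So a positive multiple of $\beta^\vee\otimes\beta^\vee$ is a multiple of $\lambda\otimes\lambda$. Only finitely many pairs $(\Psi,\lambda)$ occur, so one $\ell$ works for all.

Let $\mathcal M_1\subset\mathcal M_a^\phi$ be generated by the elements $b(x,y)^\ell$.

**Step 3: $f(u)=\{u,\pi\}$ is a homomorphism $(\Lambda^\circ)^\times\to\mathcal M$, and $\mathcal M=\operatorname{im}(f)\,\mathcal M_1$.**

Both $\{\,,\}$ and $b$ are trivial on pairs of units of $\Lambda$. Let $y,u\in(\Lambda^\circ)^\times$ and $x\in B^\times$. Since $|k_v|\ge7$, counting points on a conic and using Hensel's lemma gives integral units $z,w$ with $yz^2+uw^2=1$. By (3), $\{yz^2,xuw^2\}=\{yz^2,x\}$. By (4), this reduces to
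$$\{y,xu\}=\{y,x\}.\tag{8}$$
The cocycle identity in (2) now shows that $f$ is a homomorphism.

Work modulo $\operatorname{im}(f)\mathcal M_1$. After cutting, an element of $B^\times$ has the form $\pi^iuz^\ell$, with $0\le i<\ell$ and $u$ an integral unit. Since $b(u,\pi)=f(u^2)$, the pairing $b$ becomes trivial. By (4), symbols then depend only on square classes.

After cutting again, each argument of a symbol is $u$ or $\pi u$. The last two identities in (2) reduce to the case where the first argument is an integral unit. By (8), such a symbol is trivial or lies in $\operatorname{im}f$. Step 1 completes Step 3.

**Step 4: conclusion.**

Put $n=2\ell$. We have $\partial f(u)=\bar u$ and $\partial b(x,y)=((x,y)_v^2)_v$. So $\partial\mathcal M\subset\mathcal T_a$ and $\partial\mathcal M_1\subset\mathcal T_a^{\,n}$.

Suppose $\xi\in f(u)\mathcal M_1$ and $\partial\xi\in\mathcal T_a^{\,n}$. By Hensel's lemma $u=u_1^nu_2$, where $u_2=1$ outside a finite set of places independent of $j$. On the piece given by that set, $\pi$ is a unit of $\Lambda$, so $f(u_2)=1$. Finally $f(u_1^n)=b(u_1,\pi)^\ell\in\mathcal M_1$. Hence $\xi\in\mathcal M_1\subset\mathcal M_a^\phi$. ∎

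## 6. From local symbols to G(R)/E(R)

Let $\mathcal K=G(R)/E(R)$, and let $\mathcal K^\phi$ be the image of $\phi(\mathrm{SL}_2(R))$ in it. Theorem C says that $\mathcal K=\mathcal K^\phi$. For admissible $a$, put
$$\mathcal K_a=(G(R)\cap E(R_a))/E(R).$$
Write $\{y,x\}_\psi\in\mathcal M_a$ for the symbols defined by $\psi:E_2(L\otimes_KB)\to G(B)$.

If $a,a'$ are admissible and coprime, then $\Lambda_{aa'}=\Lambda_a\times\Lambda_{a'}$ and $B_{aa'}=B_a\times B_{a'}$. Hence $\mathcal M_{aa'}=\mathcal M_a\times\mathcal M_{a'}$.

**Proposition 6.1.** *There are surjective homomorphisms $\delta_a:\mathcal M_a\to\mathcal K_a$ such that:*

1. *$\delta_a\{y,x\}_\psi=1$ for $x,y\in(L\otimes_KR_a)^\times$;*
2. *$\delta_a(\mathcal M_a^\phi)\subset\mathcal K^\phi$;*
3. *$\delta_{aa'}(\xi,1)=\delta_a(\xi)$ if $a,a'$ are coprime.*

*Proof.* Give $B$ the ring topology in which the $a^k\Lambda$ form a basis of neighbourhoods of zero. It need not be Hausdorff. By (1), $R/a^kR=\Lambda/a^k\Lambda$. So $R$ is dense in $\Lambda$, $R_a$ is dense in $B$, and the preimage of $a^k\Lambda$ in $R_a$ is $a^kR$. By Lemma 5.1, $E(R_a)$ is dense in $G(B)$, and the closure of $E(R)$ is the open subgroup $G(\Lambda)$.

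Let $\tilde G$ be the set of pairs $(g,Y)$, where $Y\in E(R_a)/E(R)$ and $g\in G(B)$ lies in the closure of $Y$. Define
$$(g,Y)(g',Y')=(gg',\,xY'),\qquad\text{for }x\in Y\text{ sufficiently close to }g .$$
By Lemma 4.2, applied to a representative of $Y'$, this is independent of $x$. If also $x'\in Y'$ is close to $g'$, then $xx'$ represents $xY'$ and is close to $gg'$. So the product lies in $\tilde G$ and is associative.

The projection $\tilde G\to G(B)$ is onto, and its fibre over $1$ is the group $\mathcal K_a$. Hence $\tilde G$ is a group. Each class in $\mathcal K_a$ has representatives arbitrarily close to $1$, so Lemma 4.2 also shows that $\mathcal K_a$ is central.

This central extension has two splittings:
$$g\mapsto(g,E(R))\ \text{ over }G(\Lambda),\qquad x\mapsto(x,xE(R))\ \text{ over }E(R_a).$$
The first shows that the universal central extension induces a map $\hat G\to\tilde G$. Its restriction to the kernels is $\delta_a$. On $g\in G(R)\cap E(R_a)$, the two splittings differ by the class of $g$ in $\mathcal K_a$. Both are defined on perfect groups, so $\mathcal K_a\subset[\tilde G,\tilde G]$, and $\delta_a$ is onto.

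Assertion 1 follows from the second splitting, since $\psi(E_2(L\otimes R_a))\subset E(R_a)$.

For assertion 2, pull $\tilde G$ back to $\mathrm{SL}_2(B)$ along $\phi$. Consider the pairs $(h,Y)$ for which $h$ lies in the closure of $\{x\in\mathrm{SL}_2(R_a):\phi(x)\in Y\}$. This set is closed under multiplication. For $z\in B$, choose $z_0\in R_a$ with $z-z_0\in\Lambda$. The set contains $(e_\pm(z),\phi(e_\pm(z_0))E(R))$ and its inverse, which is the corresponding pair for $-z$.

It therefore contains the commutator $(1,Y)$ of lifts of any two diagonal matrices. For this commutator, $Y$ contains some $\phi(x)$ with $x\in\mathrm{SL}_2(R_a)$ close to $1$. Then $x\in\mathrm{SL}_2(R)$, so $Y\in\mathcal K^\phi$.

For assertion 3, let $x\in E(R_a)$. The closure of $xE(R)$ in $G(B_{aa'})$ is $xG(\Lambda_a)\times G(\Lambda_{a'})$. So $(g,Y)\mapsto((g,1),Y)$ is a homomorphism between the two extensions. On kernels it is the inclusion $\mathcal K_a\subset\mathcal K_{aa'}$. ∎

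## 7. Global symbols and the proof of Theorem C

Let $n$ be as in Proposition 5.2, and let $\mathcal O_L$ be the ring of integers of $L$.

**Lemma 7.1.** *There are positive integers $m,C$ and a finite set $S_1\supset S_0$ containing the places dividing $m$, with the following property.*

*Let $V$ be a finite set of places of $K$ outside $S_1$. Put $Q=2\prod_{v\in V}|k_v|$, and let $\mathfrak a$ be the product of the primes of $L$ above $V$. Let $\zeta_w\in k_w^\times$ be given for $w\mid\mathfrak a$, and put $\zeta_w=1$ for other $w$. Then there are nonzero $x,y\in\mathcal O_L$ of height at most $Q^C$ such that:*

1. *$(x)=\mathfrak a\mathfrak b_1$ and $(y)=\mathfrak a'\mathfrak b_2$ with integral ideals, where $\mathfrak b_i\mid m$ and $\mathfrak a'$ is prime to $V\cup S_1$;*
2. *$(y,x)_w\in\zeta_w\,k_w^{\times n}$ for every $w$ not above $S_1$.*

*Proof.* Let $L_1=L(\mu_n)$. Fix a finite set $\mathcal B$ of integral ideals of $L$, prime to $n$, that represents all ideal classes and all Artin symbols in $\operatorname{Gal}(L_1/L)$. Fix a prime $\mathfrak p$ dividing neither $n$ nor any member of $\mathcal B$. Take $m$ divisible by $n$ and by all $\mathfrak p\mathfrak b$, with $\mathfrak b\in\mathcal B$. Obtain $S_1$ by adjoining the places dividing $m$ to $S_0$.

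Choose $x$ with $(x)=\mathfrak a\mathfrak p\mathfrak b$ for some $\mathfrak b\in\mathcal B$. By the unit theorem, we may take $x$ of height $Q^{O(1)}$. The field $L'=L_1(x^{1/n})$ has bounded degree and discriminant $Q^{O(1)}$.

Let $L_{\mathfrak a}$ be the ray class field of $L$ modulo $\mathfrak a$. It is unramified at $\mathfrak p$, whereas $L'/L_1$ is totally ramified above $\mathfrak p$. Hence $L'\cap L_{\mathfrak a}\subset L_1$. By class field theory, the cokernel of the norm map $\mathrm{Cl}_{\mathfrak a}(L')\to\mathrm{Cl}_{\mathfrak a}(L)$ of ray class groups is $\operatorname{Gal}(L'\cap L_{\mathfrak a}/L)$. So $\mathcal B$ represents this cokernel.

Choose a nonzero $y_0\in\mathcal O_L$ with residues $\zeta_w$ for $w\mid\mathfrak a$. Then $(y_0)$ has the same ray class as $\mathfrak b_2N_{L'/L}\mathfrak c$, for some $\mathfrak b_2\in\mathcal B$ and some ideal $\mathfrak c$ of $L'$ prime to $V\cup S_1$.

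We may take $\mathfrak c$ integral, of norm $Q^{O(1)}$. To see this, let $\mathfrak m$ be the product of $\mathfrak a\mathcal O_{L'}$ and the primes above $S_1$. Let $\mathfrak d$ be an integral ideal in the ray class of $\mathfrak c^{-1}$ modulo $\mathfrak m$. Put $\rho=N(\mathfrak{dm})^{1/[L':\mathbb Q]}$. The first minimum of the lattice $\mathfrak{dm}$ is $\gg\rho$. By Minkowski's second theorem, its covering radius is $\ll|\operatorname{disc}L'|^{1/2}\rho$. So there is $z\in\mathfrak d$ with $z\equiv1\pmod{\mathfrak m}$ and $|Nz|\le Q^{O(1)}N\mathfrak d$. Replace $\mathfrak c$ by $z\mathfrak d^{-1}$.

Put $\mathfrak a'=N_{L'/L}\mathfrak c$. Then $\mathfrak a'\mathfrak b_2=(y)$ with $y\equiv y_0\pmod{\mathfrak a}$. Multiplying $y$ by the $n$-th power of a unit makes its height $Q^{O(1)}$, and preserves its residues modulo $n$-th powers.

For $w\mid\mathfrak a$ we have $(y,x)_w=\bar y$, as required. For any other $w$ not above $S_1$,
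$$(y,x)_w=\bar x^{-w(y)}=\prod_{w'\mid w}N_{k_{w'}/k_w}\big(\overline{x^{1/n}}\big)^{-n\,w'(\mathfrak c)},$$
which is an $n$-th power. ∎

*Proof of Theorem C.* Let $\kappa\in\mathcal K$. By Lemma 4.4 and Proposition 6.1, $\kappa=\delta_a(\xi)$ for some admissible $a$ and some $\xi\in\mathcal M_a$.

Represent $\partial\xi$ by $(\zeta_v)$, with $\zeta_v\in k_v^\times$. Norms of finite fields are surjective, so we can choose $\zeta_w$ with $\prod_{w\mid v}N_{k_w/k_v}\zeta_w=\zeta_v$. Apply Lemma 7.1 to $V_j\setminus S_1$. This gives moderate sequences $x,y$ and ideals $\mathfrak a'_j$.

Let $a'_j$ be a moderate generator of $(N_{L/K}\mathfrak a_j')^{h_K}$, where $h_K$ is the class number of $K$. Then $a'$ is admissible and coprime to $a$. Since $x\mid ma$ and $y\mid ma'$, both $x$ and $y$ are units of $L\otimes_KR_{aa'}$. Put
$$\eta=\{y,x\}_\psi\in\mathcal M_{aa'} .$$

Over $K_v^{\rm ur}$, the map $\psi$ is a product of commuting long root embeddings, indexed by the $K$-embeddings $\sigma:L\to K_v^{\rm ur}$. So the $v$-component of $\partial\eta$ is
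$$\prod_\sigma(\sigma y,\sigma x)_v=\prod_{w\mid v}N_{k_w/k_v}(y,x)_w .$$
The fixed finite set $S_1$ is ignored in $\mathcal T_{aa'}$. Hence Lemma 7.1 shows that $\partial\big((\xi,1)\eta^{-1}\big)$ is an $n$-th power. By Proposition 5.2, $(\xi,1)\eta^{-1}\in\mathcal M_{aa'}^\phi$. Proposition 6.1 now gives
$$\kappa=\delta_{aa'}(\xi,1)=\delta_{aa'}\big((\xi,1)\eta^{-1}\big)\in\mathcal K^\phi .$$
This proves Theorem C, and with it Theorem A. ∎

## 8. Proof of Corollary B

By [BoT, Théorème 7.2], $G$ contains a $K$-split almost simple subgroup of the same $K$-rank. Let $\iota:H\to G$ be its simply connected cover. Apply Theorem A with $\phi$ the restriction of $\iota$ to a root $\mathrm{SL}_2$ of $H$. It suffices to show that each factor ranges inside a finite product of cyclic subgroups of $\Gamma$. This is clear for $\gamma_0$.

By Tavgen's theorem [Ta], $H(\mathcal O)$ is a product of finitely many cyclic groups. This property passes to quotients and to subgroups of finite index. So it holds for $\iota(H(\mathcal O))\cap\Gamma$, which contains the factor $\phi(h)$.

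For a root vector $X$ with coroot $\nu$, we have $\operatorname{Ad}\nu(s)X=s^2X$. Choose an $S$-unit $s$ with positive valuation at every finite place of $S$. After passing to a power, $\nu(s)\in\Gamma$. With $\mathcal O_K$ the ring of integers of $K$,
$$\exp(\mathcal OX)\cap\Gamma\ \subset\ \langle\nu(s)\rangle\,\big(\exp(\mathcal O_KX)\cap\Gamma\big)\,\langle\nu(s)\rangle .$$
The middle group is finitely generated abelian. ∎
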